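\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\dd}{\, {\rm d}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{corr}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Failure of Fourier's law in the FPU chain]{Failure of Fourier's law \\ in the FPU chain between heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Hamiltonian FPU chain, coupled to Langevin heat baths at its free ends, does not obey Fourier's law. At any temperature, its linear response conductivity cannot converge, as the length grows, to a finite value independent of the coupling to the baths. We also bound the conductivity from below uniformly in the length. No ergodic or kinetic hypothesis is made: the proof rests on a Pick inequality for the conductivity as a function of the two friction coefficients.
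\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The microscopic model}

The chain of Fermi, Pasta, Ulam and Tsingou \cite{FPU} is the standard testing ground for the microscopic theory of heat conduction. It consists of $N \geq 2$ particles of unit mass, with positions $q_n$ and momenta $p_n$. In terms of the stretches $r_n = q_{n+1} - q_n$, its energy is
$$
H(r,p) = \sum_{n=1}^N \frac{p_n^2}{2} + \sum_{n=1}^{N-1} V(r_n).
$$
Throughout this article, $V$ is a real polynomial of even degree $d \geq 4$ with positive leading coefficient. This covers the $\beta$ and $\alpha+\beta$ chains
$$
V(r) = \frac 12 r^2 + \frac \alpha 3 r^3 + \frac \beta 4 r^4, \qquad \alpha \in \mathbb{R}, \quad \beta > 0,
$$
with no smallness or convexity assumption. The ends of the chain are free. A constant tension $\tau$ applied to both ends is also allowed, since it amounts to replacing $V(r)$ by $V(r) - \tau r$.

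Simulations indicate that heat conduction in this system is anomalous, the conductivity growing like a power of $N$, see \cite{LLP97,AK,LLP03} and the recent review \cite{LLP26}. For the $\beta$ chain, kinetic theory offers an explanation. Lukkarinen and Spohn \cite{LS} proved that the current correlation of the linearized phonon Boltzmann equation decays like $t^{-3/5}$, and Mellet and Merino-Aceituno \cite{MM} derived a fractional heat equation from it. Germain, La and Menegaki \cite{GLM24} used the slow linear decay to prove nonlinear stability of the Rayleigh-Jeans equilibria; see \cite{GLM26,MX} for later developments.

These theorems concern the kinetic equation, whose derivation from the chain has only been carried out below the kinetic time scale \cite{VW}. We return here to the question that motivates them, namely whether Fourier's law holds, and we address it for the chain itself.

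\subsection{The chain between two heat baths}

We attach the first and last particles to Langevin baths with temperatures $T_-, T_+ > 0$ and frictions $\gamma_-, \gamma_+ > 0$:
\begin{equation}
\label{sde}
\begin{cases}
\dd r_n = (p_{n+1} - p_n) \dd t & \mbox{if $1 \leq n \leq N-1$} \\
\dd p_n = (V'(r_n) - V'(r_{n-1})) \dd t & \mbox{if $2 \leq n \leq N-1$} \\
\dd p_1 = (V'(r_1) - \gamma_- p_1) \dd t + \sqrt{2 \gamma_- T_-} \dd W_- \\
\dd p_N = (-V'(r_{N-1}) - \gamma_+ p_N) \dd t + \sqrt{2 \gamma_+ T_+} \dd W_+,
\end{cases}
\end{equation}
where $W_\pm$ are independent Brownian motions. There is no noise in the bulk.

This process has a unique invariant probability measure $\nu$. The stationary heat current is the mean power delivered to the right bath,
$$
J_N(T_-,T_+) = \gamma_+ \int (p_N^2 - T_+) \dd \nu.
$$
Given a temperature $T>0$, the conductance $G_N$ and the conductivity $\kappa_N$ are
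$$
G_N(\gamma_-,\gamma_+) = \lim_{\epsilon \to 0} \frac{J_N(T+\epsilon,T)}{\epsilon}, \qquad \kappa_N(\gamma_-,\gamma_+) = N G_N(\gamma_-,\gamma_+).
$$
The potential $V$ and the temperature $T$ are arbitrary but fixed, and we omit them from the notation. They enter our bounds only through
$$
\sigma^2 = \frac 1T \operatorname{Var}(r) \in (0,\infty), \qquad \mbox{where $r$ has density proportional to $e^{-V(r)/T}$.}
$$

\subsection{Making sense of Fourier's law}
\label{subsectionfourier}

Fourier's law states that the heat current is proportional to the temperature gradient, with a coefficient which is a property of the material and not of the reservoirs, see \cite{BLR}. Accordingly, we say that the chain \textit{obeys Fourier's law} if there is a finite number $\kappa$ such that
\begin{equation}
\label{fourier}
\lim_{N \to \infty} \kappa_N(\gamma_-,\gamma_+) = \kappa \qquad \mbox{for all $\gamma_-,\gamma_+ > 0$.}
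\end{equation}
In a normal conductor, the resistance $1/G_N$ is the sum of a bulk term $N/\kappa$ and of a contact resistance. The latter depends on the baths, but it is $o(N)$.

Any proof or disproof of \eqref{fourier} faces the same obstacle: the ergodic properties of long Hamiltonian chains are unknown. For instance, we have no useful bound on the relaxation time of \eqref{sde} as $N \to \infty$. The argument below does not need one.

\subsection{Main results and organization of the paper}

\textit{Section \ref{sectionresponse}} shows that $G_N$ is well defined, and expresses it through the solution of a Poisson equation (Theorem \ref{thmresponse}). This is the only place where ergodicity is used, and $N$ is fixed there.

In \textit{Section \ref{sectionfirst}}, we test the Poisson equation against quadratic expressions in the total momentum and the total length. A first consequence is that the chain is never an insulator (Theorem \ref{thmlower} and Corollary \ref{corharnack}):

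\begin{theorem*}
For all $N \geq 2$ and $\gamma_\pm > 0$,
\begin{equation}
\label{kappastar}
\kappa_N(\gamma_-,\gamma_+) \geq \kappa_*(\gamma_-,\gamma_+) := \left[ \frac{1}{\gamma_-} + \frac{1}{\gamma_+} + \sigma^2 (\gamma_- + \gamma_+) \right]^{-1}.
\end{equation}
Furthermore, changing the frictions changes $\kappa_N$ by a factor which is bounded above and below uniformly in $N$.
\end{theorem*}

\textit{Section \ref{sectionpick}} proves a much stronger form of \eqref{kappastar}: along each hyperbola $\gamma_- \gamma_+ = \gamma^2$, the Pick matrices of $\kappa_N - \kappa_*$ are nonnegative. As a result, the lower bounds at different frictions can be added up (Theorem \ref{thmaffine}):

\begin{theorem*}
Given distinct $\zeta_1, \dots, \zeta_n > 0$, there exist real numbers $w_1,\dots,w_n$, depending only on the $\zeta_j$ and with $\sum w_j = 1$, such that for all $N \geq 2$ and $\gamma > 0$,
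$$
\sum_{j=1}^n w_j \, \kappa_N \left( \gamma \zeta_j, \frac{\gamma}{\zeta_j} \right) \geq \frac 12 \sum_{j=1}^n \kappa_* \left( \gamma \zeta_j, \frac{\gamma}{\zeta_j} \right).
$$
\end{theorem*}

Under \eqref{fourier}, the left-hand side would converge to $\kappa$, while the right-hand side is as large as we wish. This gives our main result, proved in \textit{Section \ref{sectionfailure}} (Theorem \ref{thmmain} and Corollary \ref{corcontact}).

\begin{theorem*}
For any $V$ and $T$, the chain does not obey Fourier's law. More precisely, let $U \subset (0,\infty)^2$ be a nonempty open set. If, along some sequence of lengths, $\kappa_N(\gamma_-,\gamma_+)$ has the same limit $\kappa \in [0,\infty]$ for all $(\gamma_-,\gamma_+) \in U$, then
$$
\kappa = \infty.
$$
If changing the frictions within $U$ changes the resistance $1/G_N$ by $O(N^{1-a})$ for some $a>0$, then $\kappa_N \gtrsim \log N$.
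\end{theorem*}

The mechanism is as follows. Let $P$ be the total momentum and $R$ the total length. If $\gamma_- + \gamma_+ = 0$, the drift of $P + \gamma_+ R$ in \eqref{sde} vanishes identically. Such frictions are not physical, but they lie on the boundary of a complex domain to which $G_N$ extends with nonnegative real part. The resonance creates a pole there, whose strength is at least of order $1/N$. This is exactly the order of Fourier's law, so the pole survives in $\kappa_N$, and a function with a pole is not constant. The actual proof only involves real frictions.

We stress what is not proved. We do not show unconditionally that $\kappa_N \to \infty$, let alone find the exponent. One alternative remains open: $\kappa_N$ could stay bounded along a subsequence, with a limit that depends on the two frictions. This is incompatible with \eqref{fourier}, but not with the mere existence of a finite limit for a given pair of baths. The proof also uses unequal frictions and does not apply to fixed ends, and the limit $T_- - T_+ \to 0$ is taken before $N \to \infty$.

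The appendix contains the proof of ergodicity at fixed $N$.

\subsection{Earlier work on heat conduction in chains}

For anharmonic chains with a Hamiltonian bulk, the rigorous theory of the steady state is a theory at fixed $N$. It covers existence, uniqueness and convergence \cite{EPR1,RBT1,Car,CEHR}, positivity of the entropy production \cite{EPR2}, and the Green-Kubo formula \cite{RBT2}; see also \cite{KDN}. Section \ref{sectionresponse} and the appendix adapt this theory to the unpinned chain. We are not aware of an earlier lower bound on $\kappa_N$ which is uniform in $N$, nor of an earlier disproof of \eqref{fourier}, for the FPU chain.

The dependence on $N$ is understood for harmonic chains, both ordered \cite{RLL} and disordered \cite{CL,AH}. It can also be studied when a noise is added in the bulk \cite{BO05,BBO,BO11}, in which case variational formulas give bounds on Green-Kubo integrals.

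That momentum conservation should cause anomalous conduction is a familiar idea \cite{PC,LLP03}, which nonlinear fluctuating hydrodynamics turns into precise predictions \cite{Spo}. It cannot be sufficient by itself, since the rotor chain appears to conduct normally \cite{GLPV}. Consistently, our argument also needs the length $R$, which has no equilibrium variance for rotors. For asymmetric FPU potentials at low temperature, simulations show an apparently finite conductivity over a wide range of lengths, see the discussion in \cite{DDN}. Our theorem shows that this cannot be a true Fourier regime.

Two of our ingredients have precedents. Prosen \cite{Pro} and Doyon \cite{Doy} used quadratically extensive charges, such as products of conserved quantities, to bound Green-Kubo integrals of closed systems from below. Doyon also obtains superdiffusive bounds under clustering assumptions. The analytic dependence of an effective coefficient on the parameters of a medium is a classical tool in homogenization \cite{GP,AvM}. Here it is applied to the frictions, and the products of conserved quantities locate a singularity.

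\section{Notations}

We label the two ends by $\pm$, and write $p_- = p_1$, $p_+ = p_N$ and $\partial_\pm = \partial / \partial p_\pm$. The phase space is $X = \mathbb{R}^{N-1} \times \mathbb{R}^N$.

Dividing $(r,p)$ by $\sqrt T$ and replacing $V(r)$ by $V(\sqrt T r)/T$ changes neither $\gamma_\pm$, $G_N$ nor $\sigma$. From now on, we therefore take $T=1$ and set $T_\pm = 1 + \delta_\pm$. Adding a constant, we also assume $V \geq 0$.

The Gibbs measure $\mu$ is the probability measure with density proportional to $e^{-H}$, and $\langle \cdot, \cdot \rangle$, $\| \cdot \|$ refer to $L^2(\mu)$. Under $\mu$, all coordinates are independent, the $p_n$ are standard Gaussian variables, and the $r_n$ have variance $\sigma^2$. The adjoint of $\partial_\pm$ is $\partial_\pm^* = p_\pm - \partial_\pm$.

The Hamiltonian vector field is
$$
A = \sum_{n=1}^{N-1} \left[ (p_{n+1} - p_n) \partial_{r_n} + V'(r_n) (\partial_{p_n} - \partial_{p_{n+1}}) \right].
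$$
It is divergence free and $AH = 0$. The semigroup of \eqref{sde} is denoted $S_t$, and its generator is
$$
L_\delta = A - \sum_\pm \gamma_\pm \partial_\pm^* \partial_\pm + \sum_\pm \gamma_\pm \delta_\pm \partial_\pm^2.
$$

Constants, including those implicit in $\lesssim$ and $O(\cdot)$, may depend on $N$ in Section \ref{sectionresponse} and in the appendix. Elsewhere they do not.

\section{Linear response}
\label{sectionresponse}

\subsection{The steady state}

The following proposition is proved in the appendix.

\begin{proposition}
\label{propergodic}
For any $\gamma_\pm, T_\pm > 0$, the operator $L_\delta$ is hypoelliptic, and \eqref{sde} has a unique invariant probability measure $\nu$. If $0 < \theta < 1/\max(T_-,T_+)$, then $e^{\theta H} \in L^1(\nu)$ and there exist $C,c>0$ such that
$$
|S_t \varphi - \nu(\varphi)| \leq C e^{-ct} e^{\theta H} \qquad \mbox{whenever $|\varphi| \leq e^{\theta H}$.}
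$$
\end{proposition}

At equilibrium, that is if $\delta = 0$, the invariant measure is $\mu$. We will work with the spaces
\begin{align*}
& \mathcal{D} = \left\{ u \in \mathcal{C}^\infty(X) : \; \| u \|_{\mathcal{D}} := \sup e^{-H/4} |u| < \infty \right\}, \qquad \mathcal{D}_0 = \{ u \in \mathcal{D} : \mu(u) = 0 \}, \\
& \mathcal{W} = \left\{ u \in \mathcal{C}^\infty(X) : \; \| u \|_{\mathcal{W}}^2 := \| u \|^2 + \| \partial_- u \|^2 + \| \partial_+ u \|^2 < \infty \right\}.
\end{align*}
The product of a polynomial and a function in $\mathcal{D}$ belongs to $L^2(\mu)$.

\subsection{Integration by parts}

Let $\chi \in \mathcal{C}_c^\infty(\mathbb{R})$ take values in $[0,1]$ and equal $1$ near $0$, and let $\chi_n = \chi(H/n)$. Then $\chi_n$ has compact support, and
\begin{equation}
\label{cutoff}
A \chi_n = 0, \qquad |\partial_\pm \chi_n| \lesssim n^{-\frac 12}.
\end{equation}
Applying the Gaussian identity $\| p_\pm v \|^2 = \| v \|^2 + 2 \langle p_\pm v, \partial_\pm v \rangle$ to $v = \chi_n u$ and letting $n \to \infty$, we obtain
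\begin{equation}
\label{pu}
\| p_\pm u \| \lesssim \| u \|_{\mathcal{W}}.
\end{equation}
The same cutoff shows that $\langle p_\pm^2 - 1, u \rangle = \langle p_\pm, \partial_\pm u \rangle$ for $u \in \mathcal{W}$.

\begin{lemma}[Green's identity]
\label{lemgreen}
Let $u, u' \in \mathcal{W}$ satisfy
$$
Au = h + \sum_\pm \partial_\pm^* Y_\pm, \qquad Au' = h' + \sum_\pm \partial_\pm^* Y'_\pm,
$$
where $h,h',Y_\pm,Y'_\pm$ are smooth and belong to $L^2(\mu)$. Then
$$
\langle h, u' \rangle + \sum_\pm \langle Y_\pm, \partial_\pm u' \rangle + \langle h', u \rangle + \sum_\pm \langle Y'_\pm, \partial_\pm u \rangle = 0.
$$
\end{lemma}

\begin{proof}
Since $A$ preserves $\mu$ and $A \chi_n = 0$, we have $\int \chi_n (u' Au + u Au') \dd \mu = 0$. Insert the two equations and integrate by parts in $p_\pm$. The terms where the derivative falls on $\chi_n$ are $O(n^{-1/2})$ by \eqref{cutoff}, and the others converge by dominated convergence.
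\end{proof}

\begin{lemma}[The Poisson equation]
\label{lempoisson}
Let $|\delta_\pm| \leq \frac 12$, and let $\varphi \in \mathcal{D}$ with $\nu(\varphi) = 0$. Then $u = \int_0^\infty S_t \varphi \dd t$ belongs to $\mathcal{D} \cap \mathcal{W}$, it solves $-L_\delta u = \varphi$, and $\| u \|_{\mathcal{D}} \lesssim_\delta \| \varphi \|_{\mathcal{D}}$. The equation can be written
\begin{equation}
\label{divform}
Au = - \varphi - \sum_\pm \gamma_\pm \delta_\pm (p_\pm^2 - 1) u + \sum_\pm \gamma_\pm \partial_\pm^* \left[ \partial_\pm u + \delta_\pm (\partial_\pm u + p_\pm u) \right].
\end{equation}
\end{lemma}

\begin{proof}
The pointwise bound follows from Proposition \ref{propergodic} with $\theta = \frac 14$. By the backward Kolmogorov equation, $-L_\delta u = \varphi$ in the sense of distributions, so that $u$ is smooth by hypoellipticity. Formula \eqref{divform} follows from
$$
\partial_\pm^2 u = (p_\pm^2 - 1) u - \partial_\pm^* (\partial_\pm u + p_\pm u).
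$$
Finally, we integrate \eqref{divform} against $\chi_n^2 u \dd \mu$. The left-hand side gives zero. Since $\varphi$, $u$, $p_\pm u$ and $p_\pm^2 u$ belong to $L^2(\mu)$, we find
$$
\sum_\pm \gamma_\pm (1 + \delta_\pm) \| \chi_n \partial_\pm u \|^2 \leq C + C \sum_\pm \| \chi_n \partial_\pm u \|
$$
with $C$ independent of $n$. Hence $u \in \mathcal{W}$.
\end{proof}

For $\delta = 0$, the map $\varphi \mapsto u$ is a bounded operator $K : \mathcal{D}_0 \to \mathcal{D}_0$. Let $\Theta u(r,p) = u(r,-p)$ and $K^\dagger = \Theta K \Theta$. Since $\Theta$ anticommutes with $A$ and commutes with $\partial_\pm^* \partial_\pm$,
\begin{equation}
\label{KKdagger}
A K \varphi = - \varphi + \sum_\pm \gamma_\pm \partial_\pm^* \partial_\pm K \varphi, \qquad A K^\dagger \varphi = \varphi - \sum_\pm \gamma_\pm \partial_\pm^* \partial_\pm K^\dagger \varphi.
\end{equation}

\begin{lemma}[$L^2$ bound at equilibrium]
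\label{lemL2}
If $\varphi \in \mathcal{D}_0$, then $\| K \varphi \|_{\mathcal{W}} + \| K^\dagger \varphi \|_{\mathcal{W}} \lesssim \| \varphi \|$.
\end{lemma}

\begin{proof}
We use an argument of Lax \cite{Lax}. Lemma \ref{lemgreen} and \eqref{KKdagger} give $\langle K \varphi, \psi \rangle = \langle \varphi, K^\dagger \psi \rangle$ for $\varphi, \psi \in \mathcal{D}_0$. Thus $M = K^\dagger K$ is symmetric for the $L^2$ product, and it is bounded on $\mathcal{D}_0$, say with norm $C_0$. If $\| \varphi \| = 1$, then $\| M^k \varphi \|^2 = \langle \varphi, M^{2k} \varphi \rangle \leq \| M^{2k} \varphi \|$. Iterating,
$$
\| M \varphi \| \leq \| M^{2^j} \varphi \|^{2^{-j}} \leq C_0 \left( C \| \varphi \|_{\mathcal{D}} \right)^{2^{-j}} \to C_0 \qquad \mbox{as $j \to \infty$.}
$$
Therefore $\| K \varphi \|^2 = \langle M \varphi, \varphi \rangle \leq C_0$. Lemma \ref{lemgreen} with $u = u' = K\varphi$ gives $\sum_\pm \gamma_\pm \| \partial_\pm K \varphi \|^2 = \langle \varphi, K \varphi \rangle$, which bounds the derivatives. The bound on $K^\dagger$ follows by symmetry.
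\end{proof}

\subsection{A formula for the conductance}

The central objects of this article are
$$
F = K \left[ \gamma_+ (p_+^2 - 1) \right], \qquad f_- = \partial_- F, \qquad f_+ = \partial_+ F - p_+.
$$
They depend on $N$ and on the frictions. Since $p_+^2 - 1 = \partial_+^* p_+$, the equation satisfied by $F$ is
\begin{equation}
\label{eqF}
AF = \gamma_- \partial_-^* f_- + \gamma_+ \partial_+^* f_+.
\end{equation}

\begin{theorem}[Linear response]
\label{thmresponse}
As $\delta \to 0$, we have $J_N = G_N \cdot (T_- - T_+) + O(|\delta|^2)$, where
\begin{equation}
\label{formulaG}
G_N = \gamma_- \langle f_-, p_- \rangle = - \gamma_+ \langle f_+, p_+ \rangle.
\end{equation}
\end{theorem}

\begin{proof}
The second equality in \eqref{formulaG} is Lemma \ref{lemgreen} applied to $F$ and $H$.

By Lemma \ref{lempoisson} and the definition of $J_N$, there exists $F_\delta \in \mathcal{D} \cap \mathcal{W}$ such that
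$$
- L_\delta F_\delta = \gamma_+ (p_+^2 - T_+) - J_N.
$$
Subtracting a constant, we arrange that $\mu(F_\delta) = 0$. For $v \in \mathcal{W}$, let
$$
\ell(v) = \sum_\pm \gamma_\pm \delta_\pm \left[ \langle (p_\pm^2 - 1) F_\delta, v \rangle - \langle \partial_\pm F_\delta + p_\pm F_\delta, \partial_\pm v \rangle \right].
$$
By \eqref{pu}, $|\ell(v)| \lesssim |\delta| \, \| F_\delta \|_{\mathcal{W}} \| v \|_{\mathcal{W}}$, with a constant independent of $\delta$.

By \eqref{divform}, the difference $u = F_\delta - F \in \mathcal{D}_0$ satisfies $Au = h + \sum_\pm \partial_\pm^* Y_\pm$, where $h$ and $Y_\pm$ are such that
$$
\langle h, v \rangle + \sum_\pm \langle Y_\pm, \partial_\pm v \rangle = (J_N + \gamma_+ \delta_+) \mu(v) + \sum_\pm \gamma_\pm \langle \partial_\pm u, \partial_\pm v \rangle - \ell(v).
$$
We apply Lemma \ref{lemgreen} to $u$ and, successively, to $u' = K^\dagger u$, $u' = u$ and $u' = 1$. This gives
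$$
\| u \|^2 = \ell(K^\dagger u), \qquad \sum_\pm \gamma_\pm \| \partial_\pm u \|^2 = \ell(u), \qquad J_N + \gamma_+ \delta_+ = \ell(1).
$$
The first two identities and Lemma \ref{lemL2} imply $\| u \|_{\mathcal{W}} \lesssim |\delta| (\| F \|_{\mathcal{W}} + \| u \|_{\mathcal{W}})$, hence $\| u \|_{\mathcal{W}} \lesssim |\delta|$ for $\delta$ small. The third identity then becomes
$$
J_N = \sum_\pm \gamma_\pm \delta_\pm \langle p_\pm^2 - 1, F \rangle - \gamma_+ \delta_+ + O(|\delta|^2) = \sum_\pm \gamma_\pm \delta_\pm \langle f_\pm, p_\pm \rangle + O(|\delta|^2),
$$
which is the desired expansion.
\end{proof}

\section{First properties of the conductance}
\label{sectionfirst}

We have no control on $F$ as $N \to \infty$. The point of the next two lemmas is that they are exact identities which only involve $f_\pm$.

\begin{lemma}[Comparing two pairs of frictions]
\label{lemtwo}
Let $f_\pm, G_N$ correspond to $(\gamma_-,\gamma_+)$, and $f'_\pm, G'_N$ to $(\gamma'_-,\gamma'_+)$. Then
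\begin{equation}
\label{two}
G_N + G_N' = \sum_\pm (\gamma_\pm + \gamma'_\pm) \langle f_\pm, f'_\pm \rangle.
\end{equation}
In particular,
\begin{equation}
\label{dirichlet}
G_N = \gamma_- \| f_- \|^2 + \gamma_+ \| f_+ \|^2.
\end{equation}
\end{lemma}

\begin{proof}
The measure $\mu$ and the operator $A$ do not depend on the frictions. We may thus apply Lemma \ref{lemgreen} to $F$ and $F'$, which by \eqref{eqF} gives
$$
\gamma_- \langle f_-, f'_- \rangle + \gamma_+ \langle f_+, f'_+ + p_+ \rangle + \gamma'_- \langle f'_-, f_- \rangle + \gamma'_+ \langle f'_+, f_+ + p_+ \rangle = 0.
$$
It remains to use \eqref{formulaG}.
\end{proof}

We now introduce the total momentum and the centered total length
$$
P = \sum_{n=1}^N p_n, \qquad R = \sum_{n=1}^{N-1} \left( r_n - \mu(r_n) \right).
$$
They satisfy
\begin{equation}
\label{PR}
AP = 0, \qquad AR = p_+ - p_-, \qquad \| P \|^2 = N, \qquad \| R \|^2 \leq N \sigma^2, \qquad \langle P, R \rangle = 0.
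\end{equation}

\begin{lemma}[Momentum and length]
\label{lemPR}
For any frictions,
\begin{align}
& \gamma_- \langle f_-, P \rangle + \gamma_+ \langle f_+, P \rangle = 0, \label{idPP} \\
& \langle f_-, R \rangle = \langle f_+, R \rangle, \label{idRR} \\
& \langle f_-, P - \gamma_- R \rangle - \langle f_+, P + \gamma_+ R \rangle = 1. \label{idPR}
\end{align}
\end{lemma}

\begin{proof}
We apply Lemma \ref{lemgreen} to $F$ and three polynomials $u'$.

\smallskip

\noindent \underline{The choice $u' = P^2/2$.} Here $Au' = 0$ and $\partial_\pm u' = P$, which gives \eqref{idPP}.

\smallskip

\noindent \underline{The choice $u' = R^2/2$.} Here $Au' = R(p_+ - p_-) = \partial_+^* R - \partial_-^* R$ and $\partial_\pm u' = 0$. Thus $\langle R, f_+ + p_+ \rangle = \langle R, f_- \rangle$, which is \eqref{idRR} since $\langle R, p_+ \rangle = 0$.

\smallskip

\noindent \underline{The choice $u' = PR$.} Here $Au' = P(p_+ - p_-) = \partial_+^* P - \partial_-^* P$ and $\partial_\pm u' = R$. Thus
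$$
\gamma_- \langle f_-, R \rangle + \gamma_+ \langle f_+, R \rangle + \langle P, f_+ + p_+ \rangle - \langle P, f_- \rangle = 0,
$$
which is \eqref{idPR} since $\langle P, p_+ \rangle = 1$.
\end{proof}

\begin{theorem}[Uniform lower bound]
\label{thmlower}
For all $N \geq 2$ and $\gamma_\pm > 0$, we have $\kappa_N \geq \kappa_*$, where $\kappa_*$ is defined in \eqref{kappastar}.
\end{theorem}

\begin{proof}
By \eqref{idPR}, the Cauchy-Schwarz inequality, \eqref{dirichlet} and \eqref{PR},
$$
1 \leq G_N \left[ \frac{\| P - \gamma_- R \|^2}{\gamma_-} + \frac{\| P + \gamma_+ R \|^2}{\gamma_+} \right] \leq \frac{N G_N}{\kappa_*}. \qedhere
$$
\end{proof}

\begin{corr}[Harnack inequality]
\label{corharnack}
If $\lambda^{-1} \leq \gamma'_\pm / \gamma_\pm \leq \lambda$, then for all $N$,
$$
\lambda^{-1} \kappa_N(\gamma_-,\gamma_+) \leq \kappa_N(\gamma'_-,\gamma'_+) \leq \lambda \, \kappa_N(\gamma_-,\gamma_+).
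$$
\end{corr}

\begin{proof}
We have $\gamma_\pm + \gamma'_\pm \leq (\lambda^{\frac 12} + \lambda^{-\frac 12}) (\gamma_\pm \gamma'_\pm)^{\frac 12}$. By \eqref{two}, \eqref{dirichlet} and the Cauchy-Schwarz inequality, $G_N + G_N' \leq (\lambda^{\frac 12} + \lambda^{-\frac 12}) (G_N G_N')^{\frac 12}$. Since $G_N, G'_N > 0$, this means that $\lambda^{-1} \leq G_N'/G_N \leq \lambda$.
\end{proof}

In particular, the growth exponent of $\kappa_N$, if it exists, is the same for all frictions.

\section{The Pick inequality}
\label{sectionpick}

In this section, we fix $\gamma > 0$ and restrict the frictions to the hyperbola
$$
\gamma_- = \gamma \zeta, \qquad \gamma_+ = \gamma / \zeta, \qquad \zeta > 0.
$$
We write $\kappa_N[\zeta]$ and $\kappa_*[\zeta]$ for the corresponding values of $\kappa_N$ and $\kappa_*$. Thus
$$
\kappa_*[\zeta] = \frac{m \zeta}{1 + \zeta^2}, \qquad \mbox{where} \quad m = \frac{\gamma}{1 + \sigma^2 \gamma^2}.
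$$

\subsection{Positivity of the Pick matrices}

\begin{theorem}[Pick inequality]
\label{thmpick}
For all $N \geq 2$, $\zeta_1, \dots, \zeta_n > 0$ and $c_1, \dots, c_n \in \mathbb{C}$,
$$
\sum_{j,k} c_j \overline{c_k} \, \frac{\kappa_N[\zeta_j] + \kappa_N[\zeta_k]}{\zeta_j + \zeta_k} \geq \sum_{j,k} c_j \overline{c_k} \, \frac{\kappa_*[\zeta_j] + \kappa_*[\zeta_k]}{\zeta_j + \zeta_k} \geq \frac m2 \left| \sum_j \frac{c_j}{\zeta_j + i} \right|^2.
$$
\end{theorem}

\begin{proof}
\underline{A Gram matrix.} In the Hilbert space $L^2(\mu) \oplus L^2(\mu)$, consider the vectors
$$
v(\zeta) = \left( f_- \, , \, \zeta^{-1} f_+ \right),
$$
where $f_\pm$ correspond to the frictions $(\gamma \zeta, \gamma/\zeta)$. Since $\frac 1\zeta + \frac{1}{\zeta'} = \frac{\zeta + \zeta'}{\zeta \zeta'}$, identity \eqref{two} becomes
\begin{equation}
\label{gram}
\frac{\kappa_N[\zeta] + \kappa_N[\zeta']}{\zeta + \zeta'} = N \gamma \, \langle v(\zeta), v(\zeta') \rangle.
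\end{equation}

\smallskip

\noindent \underline{Two explicit projections.} By \eqref{idPP} and \eqref{idRR}, there are real numbers $a,b$, depending on $\zeta$, such that
$$
\langle f_-, P \rangle = \gamma_+ a, \qquad \langle f_+, P \rangle = - \gamma_- a, \qquad \langle f_-, R \rangle = \langle f_+, R \rangle = b.
$$
Then \eqref{idPR} reads $(\gamma_- + \gamma_+)(a - b) = 1$. The vectors
$$
e_1 = (P, -\gamma R), \qquad e_2 = (-\gamma R, -P)
$$
do not depend on $\zeta$, and we compute
$$
\langle v(\zeta), e_1 \rangle = \frac{\gamma (a-b)}{\zeta} = \frac{1}{1 + \zeta^2}, \qquad \langle v(\zeta), e_2 \rangle = \gamma (a-b) = \frac{\zeta}{1 + \zeta^2}.
$$

\smallskip

\noindent \underline{Bessel's inequality.} By \eqref{PR}, $e_1$ and $e_2$ are orthogonal, with squared norms at most $N(1 + \sigma^2 \gamma^2) = N\gamma/m$. Therefore
$$
N \gamma \Big\| \sum_j c_j v(\zeta_j) \Big\|^2 \geq m \left( |s_1|^2 + |s_2|^2 \right), \quad \mbox{where} \quad s_1 = \sum_j \frac{c_j}{1 + \zeta_j^2}, \quad s_2 = \sum_j \frac{c_j \zeta_j}{1 + \zeta_j^2}.
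$$
By \eqref{gram}, the left-hand side is the first sum in the statement. The right-hand side is the second sum, because
$$
\frac{\kappa_*[\zeta] + \kappa_*[\zeta']}{\zeta + \zeta'} = m \, \frac{1 + \zeta \zeta'}{(1 + \zeta^2)(1 + \zeta'^2)}.
$$
Finally, $|s_1|^2 + |s_2|^2 \geq \frac 12 |s_2 - i s_1|^2$, and $s_2 - i s_1 = \sum_j c_j/(\zeta_j + i)$.
\end{proof}

\begin{remark}
By the Nevanlinna-Pick theorem \cite{AMc}, the first inequality means that $\kappa_N - \kappa_*$ extends to a holomorphic function on $\{ \Re \zeta > 0 \}$ with nonnegative real part. The poles of $\kappa_*$ at $\zeta = \pm i$, where $\gamma_- + \gamma_+ = 0$, are thus singularities of $\kappa_N$ for every $N$. We will not use this fact, but it explains the choice of the $c_j$ below.
\end{remark}

\subsection{Adding up the lower bounds}

\begin{theorem}
\label{thmaffine}
Let $\zeta_1, \dots, \zeta_n > 0$ be distinct. There exist $w_1, \dots, w_n \in \mathbb{R}$, depending only on the $\zeta_j$, such that
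\begin{equation}
\label{weights}
\sum_j w_j = 1, \qquad \sum_j |w_j| \leq \max_j \prod_{k \neq j} \frac{\zeta_j + \zeta_k}{|\zeta_j - \zeta_k|},
\end{equation}
and such that, for all $N \geq 2$ and $\gamma > 0$,
\begin{equation}
\label{affine}
\sum_j w_j \, \kappa_N[\zeta_j] \geq \frac 12 \sum_j \kappa_*[\zeta_j].
\end{equation}
\end{theorem}

\begin{proof}
\underline{Choice of the coefficients.} Let
$$
B(z) = \prod_{j=1}^n \frac{z - \zeta_j}{z + \zeta_j}, \qquad \Phi(z) = \frac{1 - B(z)/B(i)}{z - i}.
$$
The rational function $\Phi$ is regular at $i$, vanishes at infinity, and has simple poles at the points $-\zeta_j$. We can therefore define $c_j$ by
$$
\Phi(z) = \sum_j \frac{c_j}{z + \zeta_j}.
$$
Evaluating $\Phi$ at $\zeta_k$ and at $i$ gives
\begin{equation}
\label{values}
\sum_j \frac{c_j}{\zeta_j + \zeta_k} = \frac{1}{\zeta_k - i}, \qquad \sum_j \frac{c_j}{\zeta_j + i} = - \frac{B'(i)}{B(i)} = \sum_j \frac{2 \zeta_j}{1 + \zeta_j^2} =: s.
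\end{equation}
Since $|B(i)| = 1$, computing the residue at $-\zeta_j$ gives
$$
\left| \frac{c_j}{\zeta_j + i} \right| = \frac{2 \zeta_j}{1 + \zeta_j^2} \prod_{k \neq j} \frac{\zeta_j + \zeta_k}{|\zeta_j - \zeta_k|}.
$$
Thus \eqref{weights} holds with
$$
w_j = \frac 1s \Re \frac{c_j}{\zeta_j + i}.
$$

\smallskip

\noindent \underline{Applying the Pick inequality.} By the first identity in \eqref{values},
$$
\sum_{j,k} c_j \overline{c_k} \, \frac{\kappa_N[\zeta_j] + \kappa_N[\zeta_k]}{\zeta_j + \zeta_k} = 2 \sum_k \kappa_N[\zeta_k] \Re \frac{\overline{c_k}}{\zeta_k - i} = 2 s \sum_k w_k \, \kappa_N[\zeta_k].
$$
By Theorem \ref{thmpick} and the second identity in \eqref{values}, this is at least $\frac m2 s^2$. Since $\frac m4 s = \frac 12 \sum_j \kappa_*[\zeta_j]$, we obtain \eqref{affine}.
\end{proof}

\section{Failure of Fourier's law}
\label{sectionfailure}

\begin{theorem}
\label{thmmain}
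Let $U$ be a nonempty open set with compact closure in $(0,\infty)^2$.
\begin{itemize}
\item[(i)] Assume that, along a sequence $N_k \to \infty$, the conductivity $\kappa_{N_k}(\gamma_-,\gamma_+)$ converges to the same limit $\kappa \in [0,\infty]$ for all $(\gamma_-,\gamma_+) \in U$. Then $\kappa = \infty$. In particular, Fourier's law \eqref{fourier} fails.
\item[(ii)] There exists $C$, depending only on $U$ and $\sigma$, such that for all $N \geq 2$,
$$
\sup_U \kappa_N - \inf_U \kappa_N \geq \exp \left( - C \inf_U \kappa_N \right).
$$
\end{itemize}
\end{theorem}

\begin{proof}
Choose $\gamma > 0$ and $0 < a < b$ such that $(\gamma \zeta, \gamma/\zeta) \in U$ for $\zeta \in [a,b]$, and let $c = \frac 12 \inf_U \kappa_* > 0$. For $n \geq 1$, we apply Theorem \ref{thmaffine} to the points $\zeta_j = a + \frac jn (b-a)$, $1 \leq j \leq n$. This gives
\begin{equation}
\label{cn}
\sum_{j=1}^n w_j \, \kappa_N[\zeta_j] \geq cn \qquad \mbox{for all $N$.}
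\end{equation}

\smallskip

\noindent $(i)$ Assume that $\kappa$ is finite. The weights do not depend on $N$ and add up to $1$, so letting $N = N_k \to \infty$ in \eqref{cn} gives $\kappa \geq cn$. This is absurd since $n$ is arbitrary.

\smallskip

\noindent $(ii)$ Using $(j-1)! \, (n-j)! \geq 2^{1-n} (n-1)!$ and $(n-1)! \geq (n/e)^{n-1}$, we find
$$
\prod_{k \neq j} |\zeta_j - \zeta_k| = \left( \frac{b-a}{n} \right)^{n-1} (j-1)! \, (n-j)! \geq \left( \frac{b-a}{2e} \right)^{n-1}.
$$
By \eqref{weights}, $\sum |w_j| \leq \Lambda^{n-1}$ with $\Lambda = \frac{4eb}{b-a} > 1$. Hence \eqref{cn} implies
$$
\inf_U \kappa_N + \Lambda^{n-1} \left( \sup_U \kappa_N - \inf_U \kappa_N \right) \geq cn.
$$
Let $n$ be the smallest integer such that $cn \geq 1 + \inf_U \kappa_N$. Then $\sup_U \kappa_N - \inf_U \kappa_N \geq \Lambda^{1-n}$. Furthermore, $n - 1 \lesssim \inf_U \kappa_N$, because $\inf_U \kappa_N \geq 2c$ by Theorem \ref{thmlower}. This concludes the proof.
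\end{proof}

We finally restate this result in terms of the contact resistance discussed in Section \ref{subsectionfourier}. With $U$ as above, the part of the resistance which is sensitive to the baths is measured by
$$
\Delta_N = \sup_U \frac{1}{G_N} - \inf_U \frac{1}{G_N}.
$$

\begin{corr}
\label{corcontact}
The following statements are equivalent:
\begin{itemize}
\item[(a)] $\kappa_N \to \infty$ for one pair of frictions;
\item[(b)] $\kappa_N \to \infty$ for all pairs of frictions, locally uniformly;
\item[(c)] $\Delta_N = o(N)$.
\end{itemize}
If $\Delta_N \lesssim N^{1-a}$ for some $a > 0$, then $\kappa_N \gtrsim \log N$ for every pair of frictions.
\end{corr}

\begin{proof}
Corollary \ref{corharnack} shows that (a) and (b) are equivalent. Let $x_N = \inf_U \kappa_N$. Since $\Delta_N \leq N/x_N$, (b) implies (c).

Conversely, $\sup_U \kappa_N \lesssim x_N$ by Corollary \ref{corharnack}, so that Theorem \ref{thmmain} $(ii)$ gives
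$$
\frac{\Delta_N}{N} = \frac{\sup_U \kappa_N - x_N}{x_N \sup_U \kappa_N} \gtrsim x_N^{-2} e^{-C x_N} \gtrsim e^{-(C+1) x_N}.
$$
Thus (c) implies (a). If $\Delta_N \lesssim N^{1-a}$, this inequality and Theorem \ref{thmlower} give $x_N \gtrsim \log N$, and Corollary \ref{corharnack} transfers the bound to all frictions.
\end{proof}

\appendix

\section{Ergodicity at fixed length}

We prove here Proposition \ref{propergodic}. The scheme is that of \cite{RBT1,Car,CEHR}. These works treat chains with a confining potential, so we give the argument in the variables $(r,p)$. Note that $H$ has compact sublevel sets in $X$ and that $L_\delta H$ is bounded above, so that solutions of \eqref{sde} are global.

\subsection{Smoothing and accessibility}

\begin{lemma}[H\"ormander's condition]
\label{lemhormander}
The operator $L_\delta$ is hypoelliptic, and the transition probabilities have densities $\pi_t(x,y)$ which are smooth on $(0,\infty) \times X \times X$.
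\end{lemma}

\begin{proof}
The drift is $X_0 = A - \sum_\pm \gamma_\pm p_\pm \partial_\pm$. With the convention $\partial_{r_0} = 0$, we have for $1 \leq n \leq N-1$
$$
[\partial_{p_n}, X_0] = \partial_{r_{n-1}} - \partial_{r_n} \quad \mbox{modulo $\partial_{p_n}$}, \qquad [\partial_{r_n}, X_0] = V''(r_n) (\partial_{p_n} - \partial_{p_{n+1}}).
$$
Bracketing the last field $d-2$ times with $\partial_{r_n}$ gives a nonzero constant multiple of $\partial_{p_n} - \partial_{p_{n+1}}$. Starting from $\partial_{p_1}$, we thus obtain all coordinate fields by induction on $n$. The conclusion follows from H\"ormander's theorem \cite{Hor}, see also \cite[Section 3]{CEHR}.
\end{proof}

\begin{lemma}[Minorization]
\label{lemminor}
For any compact set $Q \subset X$, there exist $c>0$ and a ball $B'$ such that $\pi_1(x,y) \geq c$ for all $x \in Q$ and $y \in B'$.
\end{lemma}

\begin{proof}
\underline{Approximate controllability.} Consider the Hamiltonian chain, without baths, with an external force $u(t)$ acting on its first particle. We claim that a smooth $u$ can steer any state, in time $\frac 12$, arbitrarily close to any other state.

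We argue by induction on the number of particles, the case of one particle being clear. The particles $2, \dots, N$ form a shorter chain, driven by the force $-V'(r_1)$. Let $u$ be a control for this shorter chain. Its trajectory depends continuously on the force in $L^1(0,\frac 12)$, by the energy estimate and Gronwall's lemma.

The polynomial $V'$ has odd degree, hence it is onto and proper. Approximating $u$ by step functions and smoothing, we find a smooth function $\rho$ such that $-V'(\rho)$ is arbitrarily close to $u$ in $L^1$. We can also prescribe $\rho$ and $\dot \rho$ at times $0$ and $\frac 12$, and we take the initial and target values of $r_1$ and $p_2 - p_1$. Now drive the shorter chain by $-V'(\rho)$, and set $r_1 = \rho$ and $p_1 = p_2 - \dot \rho$. This is a trajectory of the full chain for the force $\dot p_1 - V'(\rho)$, which proves the claim.

\smallskip

\noindent \underline{Conclusion.} The trajectory just constructed solves \eqref{sde} for suitable smooth paths $W_\pm$, which produce the force and cancel the friction. The noise is additive, so the solution depends continuously on $W_\pm$ in the uniform norm. Since the Wiener measure has full support, $\int_B \pi_{1/2}(x,z) \dd z > 0$ for every $x$ and every ball $B$.

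By Lemma \ref{lemhormander}, we can choose balls $B,B'$ such that $\pi_{1/2}$ is bounded below by a positive constant on $B \times B'$. The function $x \mapsto \int_B \pi_{1/2}(x,z) \dd z$ is positive and lower semicontinuous, hence bounded below on $Q$. The Chapman-Kolmogorov equation concludes the proof.
\end{proof}

\subsection{Dissipation at high energy}

\begin{lemma}[Lyapunov function]
\label{lemlyapunov}
Let $T^* = \max(T_-,T_+)$ and $0 < \theta < 1/T^*$. Then $S_t e^{\theta H} \lesssim e^{\theta H}$ for $0 \leq t \leq 1$, and
$$
S_1 e^{\theta H} \leq \frac 12 e^{\theta H} + C.
$$
\end{lemma}

\begin{proof}
\underline{Reduction to the dissipated energy.} Let $\Gamma_t = \sum_\pm \gamma_\pm \int_0^t p_\pm^2 \dd s$. By It\^o's formula,
$$
H_t = H_0 + (\gamma_- T_- + \gamma_+ T_+) t - \Gamma_t + M_t,
$$
where $M$ is a local martingale with quadratic variation $[M]_t \leq 2 T^* \Gamma_t$. Choose $q > 1$ with $q \theta T^* < 1$. Then
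$$
e^{\theta (M_t - \Gamma_t)} \leq \left( e^{q \theta M_t - \frac 12 q^2 \theta^2 [M]_t} \right)^{\frac 1q} e^{-\theta (1 - q \theta T^*) \Gamma_t}.
$$
The expression in parentheses is a supermartingale. By H\"older's inequality, there is $c>0$ such that
$$
S_t e^{\theta H}(x) \leq e^{Ct} e^{\theta H(x)} \left( \mathbb{E}_x e^{-c \Gamma_t} \right)^{1 - \frac 1q}.
$$
It is thus enough to prove that $\Gamma_1 \to \infty$ in probability as $H(x) \to \infty$.

\smallskip

\noindent \underline{Rescaling.} Consider a sequence of initial states with energies $E \to \infty$. Let $t_E = E^{\frac 1d - \frac 12} \to 0$ and
$$
\widetilde r(s) = E^{-\frac 1d} r(t_E s), \qquad \widetilde p(s) = E^{-\frac 12} p(t_E s).
$$
These variables solve \eqref{sde} with the potential $E^{-1} V(E^{1/d} \, \cdot)$, the frictions $t_E \gamma_\pm$ and the temperatures $T_\pm/E$. The potential converges in $\mathcal{C}^2_{\rm loc}$ to the leading monomial $V_\infty$ of $V$, while the friction and the noise tend to zero.

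Along a subsequence, the rescaled initial states converge. By Gronwall's lemma, $(\widetilde r, \widetilde p)$ then converges in probability, uniformly on $[0,1]$, to a trajectory $(r^\infty, p^\infty)$ of energy $1$ of the Hamiltonian chain with potential $V_\infty$.

If $p_1^\infty$ vanished identically, so would $V_\infty'(r_1^\infty) = \dot p_1^\infty$, hence $r_1^\infty$, hence $p_2^\infty = p_1^\infty + \dot r_1^\infty$, and so on along the chain. The energy would be zero, which is not the case. Thus $\int_0^1 (p_1^\infty)^2 \dd s > 0$, and
$$
\Gamma_1 \geq \Gamma_{t_E} \geq \gamma_- E^{\frac 12 + \frac 1d} \int_0^1 \widetilde p_1^{\,2} \dd s \to \infty \qquad \mbox{in probability.}
$$
Every sequence has such a subsequence, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propergodic}]
We use Harris' theorem in the form of \cite[Theorem 1.2]{HM}. Suppose that a Markov operator $S$ satisfies $S W \leq \frac 12 W + C$ for a function $W \geq 1$, and that on each sublevel set of $W$ its transition probabilities are bounded below by a common nonzero measure. Then $S$ has a unique invariant probability measure $\nu$, the function $W$ is integrable for $\nu$, and $|S^n \varphi - \nu(\varphi)| \lesssim e^{-cn} W$ whenever $|\varphi| \leq W$.

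By Lemmas \ref{lemminor} and \ref{lemlyapunov}, this applies to $S = S_1$ and $W = e^{\theta H}$. By uniqueness, $\nu$ is invariant under all the $S_t$. The first bound in Lemma \ref{lemlyapunov} extends the estimate to non-integer times, and hypoellipticity was proved in Lemma \ref{lemhormander}.
\end{proof}

\begin{thebibliography}{CEHR18}

\bibitem[AM02]{AMc} J. Agler and J. E. McCarthy. \emph{Pick interpolation and Hilbert function spaces}. Graduate Studies in Mathematics 44, AMS, 2002.

\bibitem[AH11]{AH} O. Ajanki and F. Huveneers. Rigorous scaling law for the heat current in disordered harmonic chain. \emph{Comm. Math. Phys.}, 301:841--883, 2011.

\bibitem[AK01]{AK} K. Aoki and D. Kusnezov. Fermi-Pasta-Ulam $\beta$ model: boundary jumps, Fourier's law, and scaling. \emph{Phys. Rev. Lett.}, 86:4029--4032, 2001.

\bibitem[AM91]{AvM} M. Avellaneda and A. J. Majda. An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows. \emph{Comm. Math. Phys.}, 138:339--391, 1991.

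\bibitem[BBO09]{BBO} G. Basile, C. Bernardin, and S. Olla. Thermal conductivity for a momentum conservative model. \emph{Comm. Math. Phys.}, 287:67--98, 2009.

\bibitem[BO05]{BO05} C. Bernardin and S. Olla. Fourier's law for a microscopic model of heat conduction. \emph{J. Stat. Phys.}, 121:271--289, 2005.

\bibitem[BO11]{BO11} C. Bernardin and S. Olla. Transport properties of a chain of anharmonic oscillators with random flip of velocities. \emph{J. Stat. Phys.}, 145:1224--1255, 2011.

\bibitem[BLR00]{BLR} F. Bonetto, J. L. Lebowitz, and L. Rey-Bellet. Fourier's law: a challenge to theorists. In \emph{Mathematical Physics 2000}, pages 128--150. Imperial College Press, 2000.

\bibitem[Car07]{Car} P. Carmona. Existence and uniqueness of an invariant measure for a chain of oscillators in contact with two heat baths. \emph{Stochastic Process. Appl.}, 117:1076--1092, 2007.

\bibitem[CL71]{CL} A. Casher and J. L. Lebowitz. Heat flow in regular and disordered harmonic chains. \emph{J. Math. Phys.}, 12:1701--1711, 1971.

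\bibitem[CEHR18]{CEHR} N. Cuneo, J.-P. Eckmann, M. Hairer, and L. Rey-Bellet. Non-equilibrium steady states for networks of oscillators. \emph{Electron. J. Probab.}, 23, paper 55, 2018.

\bibitem[DDN14]{DDN} S. G. Das, A. Dhar, and O. Narayan. Heat conduction in the $\alpha$-$\beta$ Fermi-Pasta-Ulam chain. \emph{J. Stat. Phys.}, 154:204--213, 2014.

\bibitem[Doy22]{Doy} B. Doyon. Diffusion and superdiffusion from hydrodynamic projections. \emph{J. Stat. Phys.}, 186, paper 25, 2022.

\bibitem[EPR99a]{EPR1} J.-P. Eckmann, C.-A. Pillet, and L. Rey-Bellet. Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures. \emph{Comm. Math. Phys.}, 201:657--697, 1999.

\bibitem[EPR99b]{EPR2} J.-P. Eckmann, C.-A. Pillet, and L. Rey-Bellet. Entropy production in nonlinear, thermally driven Hamiltonian systems. \emph{J. Stat. Phys.}, 95:305--331, 1999.

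\bibitem[FPU55]{FPU} E. Fermi, J. Pasta, and S. Ulam (with M. Tsingou). Studies of nonlinear problems. Los Alamos report LA-1940, 1955.

\bibitem[GLM24]{GLM24} P. Germain, J. La, and A. Menegaki. Stability of Rayleigh-Jeans equilibria in the kinetic FPU equation. arXiv:2409.01507, 2024.

\bibitem[GLM26]{GLM26} P. Germain, J. La, and A. Menegaki. A review on the kinetic theory of oscillator chains. arXiv:2606.01358, 2026.

\bibitem[GLPV00]{GLPV} C. Giardin\`a, R. Livi, A. Politi, and M. Vassalli. Finite thermal conductivity in 1D lattices. \emph{Phys. Rev. Lett.}, 84:2144--2147, 2000.

\bibitem[GP83]{GP} K. Golden and G. Papanicolaou. Bounds for effective parameters of heterogeneous media by analytic continuation. \emph{Comm. Math. Phys.}, 90:473--491, 1983.

\bibitem[HM11]{HM} M. Hairer and J. C. Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. In \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, pages 109--117. Birkh\"auser, 2011.

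\bibitem[H\"or67]{Hor} L. H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.}, 119:147--171, 1967.

\bibitem[KDN09]{KDN} A. Kundu, A. Dhar, and O. Narayan. The Green-Kubo formula for heat conduction in open systems. \emph{J. Stat. Mech.}, L03001, 2009.

\bibitem[Lax54]{Lax} P. D. Lax. Symmetrizable linear transformations. \emph{Comm. Pure Appl. Math.}, 7:633--647, 1954.

\bibitem[LLP97]{LLP97} S. Lepri, R. Livi, and A. Politi. Heat conduction in chains of nonlinear oscillators. \emph{Phys. Rev. Lett.}, 78:1896--1899, 1997.

\bibitem[LLP03]{LLP03} S. Lepri, R. Livi, and A. Politi. Thermal conduction in classical low-dimensional lattices. \emph{Phys. Rep.}, 377:1--80, 2003.

\bibitem[LLP26]{LLP26} S. Lepri, R. Livi, and A. Politi. Anomalous transport in the Fermi-Pasta-Ulam-Tsingou model: a review and open problems. arXiv:2602.15512, 2026.

\bibitem[LS08]{LS} J. Lukkarinen and H. Spohn. Anomalous energy transport in the FPU-$\beta$ chain. \emph{Comm. Pure Appl. Math.}, 61:1753--1786, 2008.

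\bibitem[MM15]{MM} A. Mellet and S. Merino-Aceituno. Anomalous energy transport in FPU-$\beta$ chain. \emph{J. Stat. Phys.}, 160:583--621, 2015.

\bibitem[MX26]{MX} A. Menegaki and H. Xiang. The inhomogeneous kinetic FPUT equation near Rayleigh-Jeans equilibria. arXiv:2610.34636, 2026.

\bibitem[Pro14]{Pro} T. Prosen. Lower bounds on high-temperature diffusion constants from quadratically extensive almost-conserved operators. \emph{Phys. Rev. E}, 89:012142, 2014.

\bibitem[PC00]{PC} T. Prosen and D. K. Campbell. Momentum conservation implies anomalous energy transport in 1D classical lattices. \emph{Phys. Rev. Lett.}, 84:2857--2860, 2000.

\bibitem[RT02a]{RBT1} L. Rey-Bellet and L. E. Thomas. Exponential convergence to non-equilibrium stationary states in classical statistical mechanics. \emph{Comm. Math. Phys.}, 225:305--329, 2002.

\bibitem[RT02b]{RBT2} L. Rey-Bellet and L. E. Thomas. Fluctuations of the entropy production in anharmonic chains. \emph{Ann. Henri Poincar\'e}, 3:483--502, 2002.

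\bibitem[RLL67]{RLL} Z. Rieder, J. L. Lebowitz, and E. Lieb. Properties of a harmonic crystal in a stationary nonequilibrium state. \emph{J. Math. Phys.}, 8:1073--1078, 1967.

\bibitem[Spo14]{Spo} H. Spohn. Nonlinear fluctuating hydrodynamics for anharmonic chains. \emph{J. Stat. Phys.}, 154:1191--1227, 2014.

\bibitem[VW26]{VW} K. Vassilev and B. Wu. Rigorous derivation of the wave kinetic equation for full $\beta$-FPUT system. arXiv:2605.19308, 2026.

\end{thebibliography}

\end{document}
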